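# The Landau–Lifshitz–Gilbert equation as the macroscopic limit of the Heisenberg ferromagnet at positive temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Landau–Lifshitz–Gilbert equation from the microscopic dynamics of the classical Heisenberg ferromagnet on a torus of side $L$, with thermal initial data. For the nearest-neighbour model in dimension $d\ge3$, and profiles of zero net topological charge, the mean square error on diffusive time scales is $O(T+L^{-4})$, uniformly in the temperature $T$ and the volume. In dimensions two and one, convergence holds when $T\log L\to0$ and $TL\to0$ respectively. These conditions are sharp. Deterministic Hamiltonian dynamics is included. For a Kac interaction we obtain the equation at every fixed temperature below the mean-field Curie point, with the coefficients found formally by Degond and Liu. In both models, subsequences converge to weak solutions for all times. The main tool is a bound on the thermal spin current, obtained by combining Gaussian domination with local rotations.

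## 1. Introduction

The Landau–Lifshitz–Gilbert (LLG) equation for $u:[0,t_*]\times\mathbb T^d\to S^2$ is
$$\partial_tu=a_*P_u\Delta u-b_*\,u\times\Delta u,\qquad P_u=1-u\otimes u.\tag{1}$$
It was introduced phenomenologically. Degond and Liu [7] obtained it formally from a mean-field kinetic equation with alignment, precession and noise. They expressed $a_*,b_*$ through the generalized collision invariants of [8], and they assumed that $a_*\ge0$. The underlying question is whether (1) follows from the dynamics of an actual spin system at positive temperature, as spin-wave hydrodynamics predicts [14].

**Previous results.**

- At zero temperature, the lattice dynamics is a finite-difference scheme for (1). Its continuum limit was studied by Sulem, Sulem and Bardos [22]. See also Alouges and Soyeur [1] for weak solutions with damping.
- Mean-field and large-spin limits of quantum spin systems are treated in [10, 21].
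- Rigorous limits starting from related kinetic equations are given in [17, 19, 23]. In particular, Liu and Wang [19] obtain weak solutions of the harmonic map heat flow. The preprint [2] obtains (1) from the continuum Landau–Lifshitz–Bloch equation.
- For lattice spins with thermal noise, the best result I know is due to Gao, Kirkpatrick, Marzuola, Mattingly and Newhall [12]. They treat $d=1$, without precession and with deterministic smooth data. In our units they need $T=L^{-p}$ with $p>8$. They note that the hydrodynamic limit by entropy methods is not understood for this model.

The difficulty appears when $T\gg L^{-2}$. In macroscopic units, both the noise intensity and the Dirichlet energy of a typical configuration then diverge. Energy estimates no longer control the nonlinear spin current.

**What is new.** Theorem 1 treats the nearest-neighbour model up to the Mermin–Wagner threshold in every dimension, with or without damping. In $d\ge3$ it applies at a fixed temperature as $L\to\infty$. Theorem 2 derives the Degond–Liu coefficients directly from the spin system and proves that their damping coefficient is positive. Theorem 3 continues both limits past singularities. No ergodicity assumption or classification of Gibbs states is used.

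**Method.** We combine Gaussian domination [11], entropy methods [13, 18, 24], and the relative energy used for weak–strong uniqueness by Dumas and Sueur [9]. Our functional is a modulated free energy in the spirit of [5]. The new ingredient is Lemma 4, which bounds the thermal current by this free energy although the energy itself diverges.

**Scope.** We consider pure exchange, periodic boundary conditions, and initial laws of controlled entropy. When both the temperature and the range are fixed, we prove an error bound. We do not identify the exact renormalized coefficients in that case.

## 2. Model and results

### The dynamics

Fix $d\ge1$, a damping constant $a\ge0$ and a precession constant $b\in\mathbb R$. Let $L\ge4$ be even, $\Lambda=L^{-1}\mathbb Z^d/\mathbb Z^d\subset\mathbb T^d$, and $N=L^d$. Write
$$[F]=\frac1N\sum_xF_x,\qquad \langle f,g\rangle=[f\cdot g],\qquad \|f\|^2=\langle f,f\rangle,\qquad (\Delta_Lf)_x=L^2\sum_{y\sim x}(f_y-f_x).$$
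For an interaction range $\ell\ge0$ and a temperature $T>0$, put $\varepsilon=\ell/L$ and
$$K=(1-\varepsilon^2\Delta_L)^{-1},\qquad D=\Delta_LK,\qquad \mathcal E(f)=-\tfrac12\langle f,Df\rangle,\qquad \theta=L^{d-2}/T.$$
The operator $K$ is convolution with a probability measure. These operators also act on smooth functions on $\mathbb T^d$, and $Df-\Delta f=O(\varepsilon^2+L^{-2})$ in every $C^k$ norm.

The Gibbs measure on $(S^2)^\Lambda$ is $\mu=Z^{-1}e^{-\theta\mathcal E(\sigma)}d\sigma$. The local magnetization is $h=K\sigma$. The spins follow the standard thermal spin dynamics (cf. [6]):
$$d\sigma_x=\big(aP_{\sigma_x}(D\sigma)_x-b\,\sigma_x\times(D\sigma)_x\big)dt+L\sqrt{2aT}\,\sigma_x\times\circ\,dW_x .\tag{2}$$
The $W_x$ are independent Brownian motions in $\mathbb R^3$, and $t$ corresponds to microscopic time $L^2t$. For $a=0$ the dynamics is deterministic and Hamiltonian. We write $\nu_t$ for the law at time $t$. The initial law is assumed to have a smooth positive density, and this property is preserved in time.

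Let $\lambda_k$, for $k\in\mathbb Z^d\cap(-L/2,L/2]^d$, be the eigenvalues of $-\Delta_L$. They satisfy $16|k|^2\le\lambda_k\le4\pi^2|k|^2$. The size of the thermal spin waves is measured by
$$\delta=\frac1\theta\sum_k\frac1{(1+\lambda_k)(1+\varepsilon^2\lambda_k)}\ \ge\ \frac1\theta .$$

**The nearest-neighbour model** is the case $\ell=0$. Then $h=\sigma$ and $\mu\propto\exp(T^{-1}\sum_{\text{edges}}\sigma_x\cdot\sigma_y)$. We set $m=1$ and $(a_*,b_*)=(a,b)$. Here
$$\delta\asymp TL\quad(d=1),\qquad \delta\asymp T\log L\quad(d=2),\qquad\delta\asymp T\quad(d\ge3).$$
The *nearest-neighbour limit* means $L\to\infty$ and $\delta\to0$.

**The Kac model** is the case $T=1/(\beta\ell^2)$ with $\beta>3$ fixed. Then $\mu\propto\exp(\frac\beta2\sum_{x,y}K_{xy}\sigma_x\cdot\sigma_y)$, and $\beta=3$ is the mean-field Curie point. Let $m>0$ solve $m=\coth(\beta m)-1/(\beta m)$, and put $\kappa=\beta m$. For $n\in S^2$, let $M_n$ be the probability measure on $S^2$ proportional to $e^{\kappa n\cdot\sigma}d\sigma$. Its mean is $mn$.

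The *Kac limit* means $\ell\to\infty$, $\varepsilon\to0$ and $\delta\to0$. The last condition reads $\ell^2\gg L$ in $d=1$ and $\ell^2\gg\log(L/\ell)$ in $d=2$. In $d\ge3$ it is automatic, so $\ell$ may diverge arbitrarily slowly.

### The coefficients of the Kac model

On tangent vectors at $\sigma$, let $A=a-b\,\sigma\times$ and $A^*=a+b\,\sigma\times$. Suppose $a>0$. For $p\perp n$, let $\Psi_{n,p}$ be the solution, with zero $M_n$-mean, of
$$\int A\nabla\Psi_{n,p}\cdot\nabla\zeta\,dM_n=\kappa\int(p\cdot\sigma)\,\zeta\,dM_n\qquad\text{for all }\zeta\in H^1(S^2).\tag{3}$$
It exists and is unique by Lax–Milgram. It is smooth, linear in $p$, and covariant under rotations. Define
$$\Gamma_np=\kappa P_n\int\sigma\,\Psi_{n,p}\,dM_n.$$
Taking $\zeta=\Psi_{n,p}$ in (3) gives $p\cdot\Gamma_np=a\int|\nabla\Psi_{n,p}|^2dM_n>0$ for $p\ne0$. Since $\Gamma_n$ commutes with rotations about $n$, we can define $a_*,b_*$ by
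$$m^2\Gamma_n^{-1}=a_*-b_*\,n\times,\qquad\text{and then }a_*>0.\tag{4}$$
For $a=0$, set $(a_*,b_*)=(0,bm)$.

To compare with [7], identify $n\times$ with multiplication by $i$ on $n^\perp$. Define $\mathsf c\in\mathbb C$ by $P_n\int\sigma(\sigma\cdot n)\Psi\,dM_n=\mathsf c\,P_n\int\sigma\Psi\,dM_n$. Integration by parts gives
$$\int\sigma\times\nabla\Psi\,dM_n=n\times\Gamma_np,\qquad P_n\int\nabla\Psi\,dM_n=(2/\kappa+\mathsf c)\Gamma_np.\tag{5}$$
Testing (3) with linear functions now yields
$$a_*-ib_*=m\big(a(2/\kappa+\mathsf c)-ib\big).$$
Take $a=1$, $b=-\alpha$, and noise $1/\kappa$. Then (3) is, up to a reflection and a constant factor, the coordinate-free collision invariant equation of [7], and the last formula gives their coefficients. The overall factor $m$ appears because [7] normalizes the local field to unit length. Thus (4) proves the sign condition assumed there.

### Initial data

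Let $\operatorname{Ent}$ denote relative entropy. For a deterministic field $g:\Lambda\to\mathbb R^3$, define
$$\mathcal F(\nu)=\theta^{-1}\operatorname{Ent}(\nu|\mu),\qquad \mathcal M(\nu|g)=\mathcal F(\nu)+\mathbb E_\nu\big(\mathcal E(\sigma-g)-\mathcal E(\sigma)\big).$$
Equivalently, $\mathcal M=\mathcal F+\mathbb E_\nu\langle\sigma,Dg\rangle+\mathcal E(g)$. We shall see that $\mathcal M\ge0$.

For smooth $u_0:\mathbb T^d\to S^2$, the *prepared state* is
$$\nu^{u_0}\propto e^{\theta\langle G,\sigma\rangle}\mu,\qquad G=m(u_0-Du_0).$$
It is thermal equilibrium in a slowly varying magnetic field, of size $L^{-2}$ in lattice units, which is switched off at $t=0$.

We call $u_0$ *framed* if $u_0=Re_3$ for a smooth $R:\mathbb T^d\to SO(3)$. This holds exactly when $u_0$ has degree zero on each coordinate two-torus. In particular it always holds in $d=1$.

### Results

**Theorem 1 (nearest neighbours).** *Let $\ell=0$, and let $u$ be a smooth solution of (1) on $[0,t_*]$. There are $c,C>0$, depending only on $d,a,b,t_*,u$, such that the following hold for all $L$ and $T$.*

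*(i) For every initial law, $\mathcal R(t)=\mathcal M(\nu_t|u_t)+\frac12\mathbb E\|\sigma_t-u_t\|^2$ satisfies*
$$\sup_{t\le t_*}\mathcal R(t)\le C\big(\mathcal R(0)+L^{-4}\big).$$

*(ii) If $\nu_0=\nu^{u_0}$ and $u_0$ is framed, then*
$$\sup_{t\le t_*}\Big(\mathbb E\|\sigma_t-u_t\|^2+\mathcal E(\mathbb E\sigma_t-u_t)\Big)\le CL^{-4}+C\begin{cases}T,&d\ge3,\\ T\log L,&d=2,\\ TL\log\big(2+\frac1{TL}\big),&d=1.\end{cases}$$
*For arbitrary smooth $u_0$, the bound holds with an extra factor $\log L$.*

*(iii) (Sharpness.) The prepared state satisfies $\mathbb E\|\sigma-u_0\|^2\ge c\min(1,\delta)$. Moreover, if $a>0$, then along any sequence of systems with $\mathcal F(\nu_0)$ bounded, $\int_0^{t_*}\mathbb E\|\sigma_t-u_t\|^2dt\to0$ implies $\delta\to0$.*

**Theorem 2 (all temperatures below the mean-field Curie point).** *Take the Kac limit, and let $u$ be a smooth solution of (1) with the Kac coefficients. If*
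$$\mathcal M(\nu_t|mu_t)+\mathbb E\|h_t-mu_t\|^2\to0\tag{6}$$
*at $t=0$, then (6) holds uniformly on $[0,t_*]$. Also, for every $t$ and every continuous $F$,*
$$[F(x,\sigma_x(t))]\to\iint F(x,\sigma)\,M_{u(t,x)}(d\sigma)\,dx\quad\text{in probability}.$$
*The hypothesis holds for $\nu_0=\nu^{u_0}$ if $u_0$ is framed, or if $\ell/\log^2L\to\infty$.*

A *weak solution* of (1) is a map $u\in L^\infty(0,t_*;H^1(\mathbb T^d;S^2))$ satisfying, in distributions,
$$\partial_tu=-a_*\,u\times j-b_*j,\qquad j=\sum_i\partial_i(u\times\partial_iu),$$
where we require $j\in L^2_{t,x}$ if $a_*>0$. Such a map is weakly continuous in time. Below, lattice fields are identified with piecewise constant functions.

**Theorem 3 (beyond singularities).** *Take either limit and any $t_*<\infty$. Assume that $\mathcal F(\nu_0)\le C_0$ and that $h_0\to mu_0$ in $L^2(\mathbb T^d)$ in probability. Then the laws of $h/m$ are tight in $L^2((0,t_*)\times\mathbb T^d)$. Every limit law is concentrated on weak solutions of (1) with initial value $u_0$.*

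## 3. Static estimates

We repeatedly use the entropy inequality
$$\mathbb E_\nu Y\le\mathcal F(\nu)+\theta^{-1}\log\mathbb E_\mu e^{\theta Y}.$$
Let $\mathcal E_0(f)=-\frac12\langle f,\Delta_Lf\rangle$. The essential external input is the following theorem of Fröhlich, Simon and Spencer [11]; see also [3].

**Gaussian domination.** *Let $L$ be even, $c>0$, and let $\varrho$ be a finite measure on $\mathbb R^3$. Then $g\mapsto\int e^{-c\mathcal E_0(\varphi-g)}\prod_x\varrho(d\varphi_x)$ is maximal at $g=0$.*

The case of compactly supported $\varrho$ implies the general case by monotone convergence.

For $\ell>0$, Fourier transformation shows that
$$\mathcal E(f)=\min_\varphi\Big(\frac{\|f-\varphi\|^2}{2\varepsilon^2}+\mathcal E_0(\varphi)\Big),\quad\text{with minimizer }\varphi=Kf.\tag{7}$$
Consequently $e^{-\theta\mathcal E(\sigma-g)}$ is a constant times $\int\exp\big(-\frac{\theta}{2\varepsilon^2}\|\sigma-\varphi\|^2-\theta\mathcal E_0(\varphi-g)\big)d\varphi$. Integrating over $\sigma$ produces a product measure in $\varphi$. Hence, for every $\ell\ge0$,
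$$\int e^{-\theta\mathcal E(\sigma-g)}d\sigma\le Z.\tag{8}$$

### 3.1 The current inequality

Put $\operatorname{Lip}\phi=L\max_{x\sim y}|\phi_x-\phi_y|$.

**Lemma 4.** *Let $g,\phi:\Lambda\to\mathbb R^3$ be deterministic, let $w=\sigma-g$, and set*
$$Y_{g,\phi}=\mathcal E(\sigma)-\mathcal E(w)+\langle\phi,w\times Dw\rangle-5d(\operatorname{Lip}\phi)^2\|Kw\|^2.$$
*Then $\mathbb E_\mu e^{\theta Y_{g,\phi}}\le1$. Consequently, for every $\nu$, we have $\mathcal M(\nu|g)\ge\mathcal E(\mathbb E_\nu\sigma-g)$ and*
$$\big|\mathbb E_\nu\langle\phi,w\times Dw\rangle\big|\le\mathcal M(\nu|g)+5d(\operatorname{Lip}\phi)^2\,\mathbb E_\nu\|Kw\|^2.\tag{9}$$

*Proof.* For any $R:\Lambda\to SO(3)$, the map $\sigma\mapsto R\sigma$ preserves $d\sigma$. So (8), applied to $Rg$, gives
$$\mathbb E_\mu e^{\theta(\mathcal E(\sigma)-\mathcal E(Rw))}\le1.\tag{10}$$
Put $f=Kw$. Using $Rf$ as a competitor in (7) for $\mathcal E(Rw)$, we get
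$$\mathcal E(Rw)-\mathcal E(w)\le\mathcal E_0(Rf)-\mathcal E_0(f)=\frac{L^2}N\sum_{\text{edges }xy}f_x\cdot(1-R_x^{\mathsf T}R_y)f_y.\tag{11}$$
For $\ell=0$ this is an equality.

Let $R^i_x$ be the rotation about $e_i$ through the angle $3\phi^i_x$. Then $(R^i_x)^{\mathsf T}R^i_y$ is the rotation through $\vartheta=3(\phi^i_y-\phi^i_x)$. It differs from $1+\vartheta\,e_i\times$ by at most $\vartheta^2/2$ in operator norm. The linear term in (11) is the first variation of $\mathcal E_0$ in the direction $3\phi^ie_i\times f$. Therefore
$$\mathcal E(R^iw)-\mathcal E(w)\le-3\langle\phi^ie_i,f\times\Delta_Lf\rangle+\tfrac{9d}2(\operatorname{Lip}\phi)^2\|f\|^2.$$
Since $w=f-\varepsilon^2\Delta_Lf$ and $Dw=\Delta_Lf$, we have $f\times\Delta_Lf=w\times Dw$. Averaging over $i$ gives
$$Y_{g,\phi}\le\tfrac13\sum_{i=1}^3\big(\mathcal E(\sigma)-\mathcal E(R^iw)\big).$$
Convexity of the exponential and (10) prove the first claim.

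The entropy inequality, applied with $\pm\phi$, gives (9). In particular $\mathcal M\ge0$. Finally, $\mathcal M(\nu|g)=\mathcal M(\nu|\mathbb E_\nu\sigma)+\mathcal E(\mathbb E_\nu\sigma-g)$. ∎

### 3.2 Infrared bounds

Let $\bar\sigma=[\sigma]$, and let $\Pi_\tau$ be the projection onto the modes with $\lambda_k>\tau$, where $\tau>0$.

**Lemma 5.** *We have $\mathbb E_\mu\|h-\bar\sigma\|^2\le4\delta$. For every $\nu$, $\ \mathbb E_\nu\|\Pi_\tau h\|^2\le4\mathcal F(\nu)/\tau+8\delta$.*

*Proof.* By (8), every mean-zero $f$ satisfies
$$\mathbb E_\mu e^{\langle f,h\rangle}\le e^{\langle f,\mathsf Cf\rangle/2},\qquad \mathsf C=\theta^{-1}K(-\Delta_L)^{-1}.$$
The eigenvalues $c_k$ of $\mathsf C$ obey $c_k\le1/(\theta\lambda_k)$ and $3\sum_{k\ne0}c_k\le4\delta$. Expanding to second order in $f$ proves the first claim.

Next, average the inequality over a centred Gaussian $f$ with covariance $\frac12\theta\tau\Pi_\tau$. This gives
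$$\mathbb E_\mu e^{\frac{\theta\tau}4\|\Pi_\tau h\|^2}\le\prod_{\lambda_k>\tau}\big(1-\tfrac12\theta\tau c_k\big)^{-3/2}\le e^{2\theta\tau\delta}.$$
Now apply the entropy inequality. ∎

### 3.3 Local equilibrium in the Kac model

The next lemma is a quantitative form of mean-field theory; compare [4].

**Lemma 6.** *In the Kac limit, suppose $\mathcal F(\nu)\le C_0$. On an extension of the probability space there is a random field $n:\Lambda\to S^2$ such that*
$$\mathbb E\|h-mn\|^2=o(1),\qquad \mathbb E\Big|\Big[F_x(\sigma_x,n)-\int F_x(\cdot,n)\,dM_{n_x}\Big]\Big|=o(1).$$
*The errors are uniform in $\nu$ and in measurable $F_x$ with $|F_x|\le1$. Each $F_x$ may depend on the whole field $n$.*

*Proof.* Given $\sigma$, let $\varphi$ be Gaussian with mean $h$ and covariance $\beta^{-1}K_{xy}I_3$. Call the resulting joint laws $\tilde\nu$ and $\tilde\mu$, and put $n=\varphi/|\varphi|$. Then
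$$N^{-1}\operatorname{Ent}(\tilde\nu|\tilde\mu)=\beta\varepsilon^2\mathcal F(\nu)=o(1),\qquad \mathbb E\|\varphi-h\|^2=3K_{00}/\beta.$$
Here $K_{00}\le L^{-1}\sum_{j\in\mathbb Z}(1+16\varepsilon^2j^2)^{-1}\le2/\ell$ once $\ell\le L$.

The density of $\tilde\mu$ is proportional to
$$\exp\sum_x\big(\beta\varphi_x\cdot\sigma_x-\tfrac\beta2\varphi_x\cdot(K^{-1}\varphi)_x\big).$$
So, given $\varphi$, the spins are independent with laws proportional to $e^{\beta\varphi_x\cdot\sigma}d\sigma$. The marginal density of $\varphi$ is proportional to $\exp(-\theta\mathcal E_0(\varphi)-\sum_xV(\varphi_x))$, where
$$V(\xi)=\frac\beta2|\xi|^2-\log\frac{\sinh\beta|\xi|}{\beta|\xi|}+\text{const},\qquad\min V=0.$$
The function $\coth r-1/r$ is strictly concave on $(0,\infty)$, with slope $1/3$ at zero. Hence $V$ has a nondegenerate radial minimum exactly at $|\xi|=m$. Also $\nabla^2V\le\beta$. Thus
$$c(|\xi|-m)^2\le V(\xi)\le\tfrac\beta2|\xi-me_3|^2.$$
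For small $s>0$, the lower bound implies $\frac12V(\xi)\ge\frac{\beta s}2|\xi|^2-\beta s$. Bounding numerator and denominator by Gaussian integrals, we obtain
$$\frac1N\log\mathbb E_{\tilde\mu}e^{\frac12\sum_xV(\varphi_x)}\le\beta s+\frac3{2N}\sum_k\log\frac{1+\varepsilon^2\lambda_k}{s+\varepsilon^2\lambda_k}\le\beta s+\frac{3K_{00}}{2s}.$$
Take $s=\ell^{-1/2}$. The entropy inequality gives
$$\mathbb E\|\varphi-mn\|^2+\mathbb E\|h-mn\|^2\le C\big(\ell^{-1/2}+\varepsilon^2\mathcal F(\nu)\big).\tag{12}$$

Let $S=\sum_x(F_x-\mathbb E_{\tilde\mu}(F_x|\varphi))$. Hoeffding's lemma gives $\mathbb E_{\tilde\mu}e^{s|S|}\le2e^{Ns^2/2}$ for all $s>0$. By the entropy inequality, $\mathbb E_{\tilde\nu}|S|/N=o(1)$. Finally, the conditional law of $\sigma_x$ under $\tilde\mu$ is within $C|\varphi_x-mn_x|$ of $M_{n_x}$ in total variation. So (12) finishes the proof. ∎

### 3.4 The prepared states

For $g$ with $|g_x|=m$, put $\mathcal X(\nu|g)=m^2-\mathbb E_\nu\langle\sigma,g\rangle$. In the nearest-neighbour model, $\mathcal X=\frac12\mathbb E\|\sigma-g\|^2$. In the Kac limit, for smooth $g$ and bounded $\mathcal F$, Lemma 6 gives
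$$\mathcal X=\tfrac12\mathbb E\|h-g\|^2+o(1)=\tfrac12\mathbb E\|K(\sigma-g)\|^2+o(1).\tag{13}$$

**Lemma 7.** *For $\nu_0=\nu^{u_0}$, the quantity $\mathcal R(0)$ obeys the bounds in Theorem 1(ii). The last sentence of Theorem 2 also holds.*

*Proof.* By the Gibbs variational principle, $\nu^{u_0}$ minimizes $(\mathcal M+\mathcal X)(\,\cdot\,|mu_0)$. So it suffices to construct a trial law.

*A uniformly magnetized state.* Under $\mu$, the direction $\hat\sigma=\bar\sigma/|\bar\sigma|$ is uniform on $S^2$ and independent of all rotation-invariant observables. Put $\eta^2=\min(1,\delta+L^{-4})$. Let $\nu'$ be $\mu$ conditioned on $|\hat\sigma-e_3|\le\eta$. Then
$$\mathcal F(\nu')=\theta^{-1}\log(4/\eta^2)\le C\delta\log(2+1/\delta).$$
If $\ell=0$ and $d\ge2$, we also have $\mathcal F(\nu')\le C\theta^{-1}\log L\le C\delta$.

Note that $\|h-m\hat\sigma\|\le2\|h-\bar\sigma\|+\||h|-m\|$. Lemma 5 and (12) therefore give
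$$E':=\mathbb E_{\nu'}\|h-me_3\|^2\le C(\delta+L^{-4})+C\ell^{-1/2},$$
where the last term is present only in the Kac model.

*Rotating it.* Choose $R:\Lambda\to SO(3)$ with $Re_3=u_0$, and let $\nu''$ be the law of $R\sigma$ under $\nu'$. Entropy relative to $d\sigma$ is unchanged. So, with $w=\sigma-me_3$,
$$\mathcal M(\nu''|mu_0)=\mathcal F(\nu')+\mathbb E_{\nu'}\big(\mathcal E(Rw)-\mathcal E(w)\big),\qquad\mathcal X(\nu''|mu_0)=\mathcal X(\nu'|me_3).$$
The last quantity equals $E'/2$ if $\ell=0$, and it is always at most $\sqrt{E'}$.

The law $\nu'$ is invariant under translations and under the reflection $z\mapsto x+y-z$. After taking expectations in (11), we may therefore replace $1-R_x^{\mathsf T}R_y$ by its symmetric part, $\frac12(R_x-R_y)^{\mathsf T}(R_x-R_y)$. Hence
$$\mathcal M(\nu''|mu_0)\le\mathcal F(\nu')+E'\cdot\frac{L^2}{2N}\sum_{\text{edges}}|R_x-R_y|^2.$$
If $u_0$ is framed, we take $R$ smooth, and the factor multiplying $E'$ is bounded.

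In general, choose $p\in S^2$ and put $\xi=p\times u_0/|p\times u_0|$. Let $R$ have columns $(\xi,u_0\times\xi,u_0)$. Then
$$|R_x-R_y|\le C\min\big(1,\ L^{-1}|p\times u_0(x)|^{-1}\big).$$
Averaging over $p$, as in the projection method of [15], shows that the factor is $O(\log L)$ for some $p$.

This proves the nearest-neighbour bounds. In the Kac limit, under either stated hypothesis, it gives $\mathcal M+\mathcal X\le o(1)$ for $\nu^{u_0}$. (Unframed data occur only for $d\ge2$, where $\delta\le C\ell^{-2}\log L$.) In particular, $\mathcal F(\nu^{u_0})$ is bounded. Now (13) and $\mathcal M\ge0$ give (6) at $t=0$. ∎

## 4. Proof of Theorem 1

### 4.1 Evolution of the modulated free energy

This subsection applies to both models. Let $\nabla_x$ and $\operatorname{div}_x$ act on the variable $\sigma_x\in S^2$. For a function $F$ and a tangent field $B=(B_x(\sigma))$, put
$$\operatorname{Grad}F=(N\nabla_xF)_x,\qquad\operatorname{Div}B=\theta^{-1}e^{\theta\mathcal E}\sum_x\operatorname{div}_x(e^{-\theta\mathcal E}B_x)=\theta^{-1}\sum_x\operatorname{div}_xB_x+\langle B,D\sigma\rangle.$$
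Since $\operatorname{div}_x(\sigma_x\times\nabla_xF)=0$ and $N/\theta=TL^2$, the generator of (2) is
$$\mathcal LF=\operatorname{Div}(A^*\operatorname{Grad}F).$$
Define the tangent field $v=-\theta^{-1}\operatorname{Grad}\log(d\nu_t/d\mu)$. Integration by parts gives
$$\mathbb E\operatorname{Div}B=\mathbb E\langle B,v\rangle,\qquad\frac d{dt}\mathbb EF=\mathbb E\langle\operatorname{Grad}F,Av\rangle,\qquad\frac d{dt}\mathcal F=-\mathbb E\langle Av,v\rangle=-a\,\mathbb E\|v\|^2.\tag{14}$$
In particular, $\mu$ is invariant and $\mathcal F$ does not increase. Taking $B=\phi\times\sigma$ with deterministic $\phi$ gives the torque identity
$$\mathbb E(\sigma_x\times v_x)=\mathbb E\big(\sigma_x\times(D\sigma)_x\big).\tag{15}$$

Let $g=mu$ and $w=\sigma-g$. Write $\partial_tg=\omega\times g+r$, where the deterministic field $\omega$ will be chosen later. By (14),
$$\dot{\mathcal M}=-\mathbb E\langle Av,v-Dg\rangle+\mathbb E\langle Dw,\partial_tg\rangle.$$
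We have $\langle Dw,\omega\times g\rangle=\langle\omega,\sigma\times Dw\rangle-\langle\omega,w\times Dw\rangle$. Applying (15) to the first term yields
$$\dot{\mathcal M}=\mathbb E\Big(\langle\omega\times\sigma-Av,\,v-Dg\rangle-\langle\omega,w\times Dw\rangle+\langle w,Dr\rangle\Big).\tag{16}$$
Since $r\perp g$, we also have
$$\dot{\mathcal X}=\mathbb E\big(\langle g,\omega\times\sigma-Av\rangle-\langle w,r\rangle\big).\tag{17}$$

### 4.2 Parts (i) and (ii)

Choose $\omega=a\,g\times Dg+b\,Dg$. Put $q=v-P_\sigma Dg$ and $z=(w\times Dg)\times\sigma$. Since $P_\sigma Dg=(\sigma\times Dg)\times\sigma$,
$$\omega\times\sigma-Av=-a(q+z)+b\,\sigma\times q.$$
Both $q$ and $z$ are tangent at $\sigma$, so $\langle g,q+z\rangle=-\langle w,q+z\rangle$. By (15),
$$\mathbb E\langle g,\sigma\times q\rangle=\mathbb E\langle g,\sigma\times Dw\rangle=\mathbb E\langle g,w\times Dw\rangle.$$
Adding (16) and (17) therefore gives
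$$\frac d{dt}(\mathcal M+\mathcal X)=\mathbb E\Big(-a\langle q+z,q-w\rangle+\langle bg-\omega,w\times Dw\rangle+\langle w,Dr-r\rangle\Big).\tag{18}$$

Now let $\ell=0$, so that $\mathcal M+\mathcal X=\mathcal R$. We bound the three terms in turn.

- The first is at most $\frac a4\|z+w\|^2\le C\|w\|^2$.
- The field $bg-\omega$ is uniformly Lipschitz. By (9), the second has expectation at most $C\mathcal R$.
- The residual $r=(aP_u-b\,u\times)(\Delta u-\Delta_Lu)$ is $O(L^{-2})$ in $C^2$. So the third is at most $\|w\|^2+CL^{-4}$.

Thus $\dot{\mathcal R}\le C\mathcal R+CL^{-4}$, which proves (i). Part (ii) follows from (i) and Lemmas 4 and 7.

### 4.3 Part (iii)

We use a nonequilibrium version of Mermin's argument [20].

Let $G$ be any deterministic field, put $\mathcal E^G=\mathcal E-\langle G,\sigma\rangle$, and write $\nu=f\,e^{-\theta\mathcal E^G}d\sigma$ with $f$ smooth and positive. Set
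$$S=\theta^{-2}\mathbb E_\nu\|\operatorname{Grad}\log f\|^2,\qquad E=\mathbb E_\nu\|\sigma-u\|^2,$$
where $u$ is a deterministic unit field. We claim that
$$E\le1\quad\Longrightarrow\quad\delta^2\le9E\big(2(1+\|G\|)\delta+S\big).\tag{19}$$

We have $\sum_i\mathbb E\langle e_i\times u,e_i\times\sigma\rangle=2-E\ge1$. So some $e=e_i$ satisfies $\mathbb E\langle e\times u,e\times\sigma\rangle\ge1/3$. Define
$$Z_k=\sum_x\exp(2\pi ik\cdot x)\,(e\times\sigma_x)\cdot\nabla_x,\qquad F_k=\big[\exp(-2\pi ik\cdot x)\,(e\times u_x)\cdot\sigma_x\big],$$
and put $U_k=Z_k\mathcal E^G$ and $V_k=-\theta^{-1}Z_k\log f$. By Parseval, $\sum_k\mathbb E|F_k|^2\le E$ and $\sum_k\mathbb E|V_k|^2\le S$.

Integration by parts gives $\mathbb EZ_kF=\theta\,\mathbb E\big(F(U_k+V_k)\big)$ for every smooth $F$. Computing edge by edge, $|Z_k\overline{U_k}|\le\lambda_k+\|G\|$. Since $|U+V|^2\le2\operatorname{Re}\overline U(U+V)+|V|^2$, the choice $F=\overline{U_k}$ yields
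$$\mathbb E|U_k+V_k|^2\le2(\lambda_k+\|G\|)/\theta+\mathbb E|V_k|^2.$$
Now take $F=F_k$, for which $Z_kF_k=\langle e\times u,e\times\sigma\rangle$. We obtain
$$\frac1{3\theta}\le\big(\mathbb E|F_k|^2\big)^{1/2}\Big(\frac{2(\lambda_k+\|G\|)}\theta+\mathbb E|V_k|^2\Big)^{1/2}.$$
Divide by $1+\lambda_k$, sum over $k$, and apply Cauchy–Schwarz. This proves (19).

For the prepared state, take $G=u_0-Du_0$. Then $S=0$, and (19) gives the first assertion of (iii).

For the second, take $G=0$. By (14), $\int_0^{t_*}S\,dt\le\mathcal F(\nu_0)/a$. Hence there are times at which $S$ stays bounded and $E\to0$. Then (19) forces $\delta\to0$. ∎

## 5. Proof of Theorem 2

The hypothesis bounds $\mathcal F(\nu_0)$, and hence $\mathcal F(\nu_t)$. So Lemma 6 and (13) apply, with errors uniform in $t$. It suffices to prove (6); the other assertions then follow from Lemmas 6 and 7.

If $a=0$, use (18). The first term is absent, and $r=b\,g\times(Dg-\Delta g)\to0$ in $C^2$. By (9) and (13), $\frac d{dt}(\mathcal M+\mathcal X)\le C(\mathcal M+\mathcal X)+o(1)$. Gronwall's lemma gives (6).

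Assume from now on that $a>0$. Put $X=\frac12\mathbb E\|h-g\|^2$, and choose $\omega=u\times\partial_tu$, so that $r=0$.

**Step 1: correctors.** At each $(t,x)$, define the following functions and fields on $S^2$:
$$\Psi=\Psi_{u,\partial_tu},\qquad B=\omega\times\sigma-A\nabla\Psi,\qquad\chi=(\sigma-g)\cdot\Delta g-\Psi,\qquad\chi'=\partial_t\chi+(\omega\times\sigma)\cdot\nabla\chi.$$
We have $\operatorname{div}(e^{\kappa u\cdot\sigma}\omega\times\sigma)=-\kappa(\sigma\cdot\partial_tu)e^{\kappa u\cdot\sigma}$. So (3) says that
$$\operatorname{div}(e^{\kappa u\cdot\sigma}B)=0.\tag{20}$$

Let $\bar\chi(t,n)=\int\chi\,dM_n$. It vanishes at $n=u$. Its gradient in $n$ at that point is $m^2P_u\Delta u-\Gamma_u\partial_tu$, which is zero by (1) and (4).

Let $Q_t\in SO(3)$ solve $\dot Q=\omega\times Q$ with $Q_0=1$. For every $t$, the function $n\mapsto\bar\chi(t,Q_tn)$ vanishes to second order at $n=u_0$. The same is then true of its time derivative, which equals $\int\chi'\,dM_{Q_tn}$ by rotation covariance. Hence
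$$\Big|\int\chi\,dM_n\Big|+\Big|\int\chi'\,dM_n\Big|\le C|n-u|^2.$$
From now on these objects are evaluated at $(t,x,\sigma_x)$. Lemma 6 gives
$$|\mathbb E[\chi]|+|\mathbb E[\chi']|\le CX+o(1).\tag{21}$$

**Step 2: the corrected free energy.** Put $q=v-\nabla\Psi$, so that $\omega\times\sigma-Av=B-Aq$. By (14),
$$\frac d{dt}\mathbb E[\chi]=\mathbb E[\chi']-\mathbb E\langle B-Aq,\nabla\chi\rangle,\qquad\nabla\chi=P_\sigma\Delta g-\nabla\Psi.$$
Subtracting this from (16) gives
$$\frac d{dt}\big(\mathcal M-\mathbb E[\chi]\big)=\mathbb E\langle B-Aq,\ q+\Delta g-Dg\rangle-\mathbb E[\chi']-\mathbb E\langle\omega,w\times Dw\rangle.\tag{22}$$

It remains to control $\mathbb E\langle B,q\rangle$. Set $\rho_x=e^{\beta(g_x-h_x)\cdot\sigma_x}$. As a function of $\sigma_x$ alone, $\rho_xe^{-\theta\mathcal E}$ is proportional to $e^{\kappa u_x\cdot\sigma_x}$. So (20) implies
$$\operatorname{Div}(\rho B)=0,\qquad\beta\varepsilon^2\operatorname{Div}(\rho\Psi B)=\langle\rho B,\nabla\Psi\rangle.$$
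By (14), it follows that $\mathbb E\langle\rho B,q\rangle=-\beta\varepsilon^2\,\mathbb E\langle\rho\Psi B,v\rangle$. Also $|1-\rho_x|\le C|h_x-g_x|$ and $\|v\|\le\|q\|+C$. Therefore
$$|\mathbb E\langle B,q\rangle|\le\tfrac a4\mathbb E\|q\|^2+CX+o(1).$$
Insert this in (22), use $\langle Aq,q\rangle=a\|q\|^2$ together with (9) and (21), and integrate. We obtain
$$\mathcal M(t)+\frac a2\int_0^t\mathbb E\|q\|^2\le C_1X(t)+C\int_0^t(\mathcal M+X)+o(1).\tag{23}$$

**Step 3: the distance.** By (14),
$$\dot X=\mathbb E\langle K(h-g),Aq\rangle+\mathbb E\langle K(h-g),A\nabla\Psi-\partial_tg\rangle+o(1).$$
Testing (20) with linear functions gives $\int B\,dM_u=0$, that is, $\int A\nabla\Psi\,dM_u=\partial_tg$. Hence
$$\Big|\int(A\nabla\Psi-\partial_tg)\,dM_n\Big|\le C|n-u|.$$
In the second term of $\dot X$, replace $h$ by $mn$ and apply Lemma 6. That term is then at most $CX+o(1)$. Young's inequality on the first term gives
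$$(C_1+1)X(t)\le\frac a2\int_0^t\mathbb E\|q\|^2+C\int_0^tX+o(1).$$
Add this to (23) and apply Gronwall's lemma. This proves (6). ∎

## 6. Proof of Theorem 3

Let $\mathbf P$ and $\mathbf P_\mu$ be the path laws started from $\nu_0$ and $\mu$. Then $\operatorname{Ent}(\mathbf P|\mathbf P_\mu)\le C_0\theta$, and $\theta\ge1/\delta\to\infty$.

Call a path functional $Y$ *admissible* if $\mathbf E_\mu e^{\theta Y}\le1$. We use two facts.

**(A)** If $Y_1,Y_2$ are admissible, then $\mathbf E\max(Y_1,Y_2)\le C_0+\theta^{-1}\log2$. This is the entropy inequality.

**(B)** Suppose countably many admissible functionals $Y_i$ converge jointly in law under $\mathbf P$. Then the supremum of their limits is almost surely finite.

To prove (B), note that $\mathbf P_\mu(\max_{i\le k}Y_i>s)\le ke^{-\theta s}$. For large $\theta$, the entropy inequality for events gives
$$\mathbf P\Big(\max_{i\le k}Y_i>s\Big)\le\frac{C_0\theta+\log2}{\theta s-\log k}\longrightarrow\frac{C_0}s.$$
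Let $k\to\infty$, and then $s\to\infty$.

For any time interval $I$, the following functionals are admissible:
$$\frac1{|I|}\int_IY_{g_t,\phi_t}(\sigma_t)\,dt,\qquad\text{and, if }a>0,\qquad\int_I\big(\operatorname{Div}B_t-a^{-1}\|B_t\|^2\big)(\sigma_t)\,dt.\tag{24}$$
Here $B_t$ is any smooth tangent field. The first is admissible by Lemma 4, stationarity and Jensen's inequality. For the second, call the integrand $U$. Every smooth $F$ satisfies
$$\int F(\mathcal LF+\theta UF)\,d\mu=-\frac a\theta\int\Big\|\operatorname{Grad}F+\frac\theta aFB\Big\|^2d\mu\le0.$$
So the Feynman–Kac evolution is a contraction on $L^2(\mu)$, which gives admissibility.

**Step 1: tightness.** Apply (A) to $Y_{0,\pm\phi}(\sigma_t)$. This gives
$$\mathbf E|\langle\phi,\sigma_t\times D\sigma_t\rangle|\le C\big(1+(\operatorname{Lip}\phi)^2\big).\tag{25}$$
We claim that, for smooth $\psi(x)$,
$$\mathbf E|\langle\psi,\sigma_t-\sigma_s\rangle|\le C_\psi|t-s|^{1/2}.\tag{26}$$
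For $a=0$ this follows from (2) and (25). For $a>0$, the increment is $\int_s^t\operatorname{Div}(A^*P_\sigma\psi)$ plus a martingale of variance at most $2a\|\psi\|^2|t-s|/\theta$. Apply (A) and (24) with $B=\pm|t-s|^{-1/2}A^*P_\sigma\psi$ to get (26).

Each Fourier coefficient of $h$ is uniformly bounded. By (26), its expected $W^{1/4,1}(0,t_*)$ norm is bounded too. It is therefore tight in $L^2(0,t_*)$. Lemma 5 controls the high modes, so $h$ is tight in $L^2_{t,x}$.

From now on, all test functions are drawn from fixed countable, dense, rational vector spaces of smooth functions. By (25), each variable
$$J(\phi)=\int_0^{t_*}\langle\phi,\sigma\times D\sigma\rangle\,dt$$
is tight. Pass to a subsequence along which $h$ and all the $J(\phi)$ converge jointly in law, to $mu$ and $J_\infty(\phi)$. Then $|u|=1$; in the Kac case this uses Lemma 6. Smooth linear statistics of $\sigma$ and of $h$ have the same limits.

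**Step 2: identification of the current.** Apply (B) to the first family in (24), with $\phi=0$, time-independent $g$, and rational intervals. By Lebesgue differentiation, almost surely,
$$\operatorname*{ess\,sup}_t\ \sup_g\int_{\mathbb T^d}\big(-mu\cdot\Delta g-\tfrac12|\nabla g|^2\big)dx<\infty.$$
Thus $u\in L^\infty_tH^1_x$.

Fix $\phi(t,x)$, and define
$$Q(f)=-\iint\sum_i\partial_i\phi\cdot(f\times\partial_if)\,dx\,dt.$$
This quadratic form is continuous on $L^2_tH^1_x$. For smooth $g(t,x)$ and $w=\sigma-g$, the difference $\int\langle\phi,w\times Dw\rangle dt-J(\phi)$ is affine in $\sigma$. It converges to $Q(mu-g)-Q(mu)$.

Now apply (B) with $I=[0,t_*]$, all $g$, and the fields $s\phi$ for $s\in\mathbb Z$. Almost surely,
$$\sup_{g,s}\Big\{s\big(J_\infty(\phi)-Q(mu)+Q(mu-g)\big)-\tfrac12\|\nabla(mu-g)\|^2_{L^2_{t,x}}-C_\phi s^2\|mu-g\|_{L^2_{t,x}}^2\Big\}<\infty.$$
Let $g\to mu$ in $L^2_tH^1_x$, and then let $s\to\pm\infty$. We conclude that
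$$J_\infty(\phi)=Q(mu)=m^2(j,\phi),\tag{27}$$
where $(\cdot,\cdot)$ is the space-time distribution pairing.

If $a=0$, equations (2) and (27) give $\partial_tu=-bm\,j$. This is the required equation in both models.

**Step 3: damping in the nearest-neighbour model.** Let $a>0$. Take
$$B=A^*P_\sigma\psi-\phi\times\sigma,$$
where $\psi,\phi$ are vector-valued and compactly supported in time. By Itô's formula,
$$\int\operatorname{Div}B\,dt=-\int\langle\partial_t\psi,\sigma\rangle dt-J(\phi)+o(1)\quad\text{in probability}.$$
By (B), (24) and (27), there is an almost surely finite $S$ such that, for all $\psi,\phi$,
$$(\partial_tu,\psi)-(j,\phi)\le S+a^{-1}\big\|(a+b\,u\times)P_u\psi-\phi\times u\big\|^2_{L^2_{t,x}}.$$
Rescaling $(\psi,\phi)$ shows that the left side is a bounded linear functional of the tangent field inside the norm. By Riesz's theorem, it is represented by some $\mathsf v\in L^2_{t,x}$ with $\mathsf v\perp u$. This means
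$$\partial_tu=a\mathsf v-b\,u\times\mathsf v,\qquad j=u\times\mathsf v.$$
Hence $j\in L^2_{t,x}$ and $\partial_tu=-a\,u\times j-bj$.

**Step 4: damping in the Kac model.** Now take scalar test functions $\psi,\zeta$ of $(t,x,\sigma)$, compactly supported in time, and set
$$B_x=A^*\nabla\psi-\phi\times\sigma_x+e^{-\beta h_x\cdot\sigma_x}\,\sigma_x\times\nabla\zeta.$$
Gradients are taken in $\sigma$. The last term has zero $\operatorname{Div}$, so Itô's formula gives
$$\int\operatorname{Div}B\,dt=-\int[\partial_t\psi]\,dt-J(\phi)+o(1).$$
By Lemma 6 and the convergence of $h$, space-time averages of smooth functions $F(t,x,\sigma_x,h_x)$ converge, jointly with $h$, to $\iiint F(t,x,\sigma,mu)\,dM_u\,dx\,dt$.

The argument of Step 3 therefore produces a tangent field $\mathsf v(t,x,\sigma)\in L^2(dM_u\,dx\,dt)$. Taking $\zeta$, $\psi$ and $\phi$ separately, it satisfies
$$\int\mathsf v\cdot(\sigma\times\nabla\zeta)\,d\sigma=0,\qquad\partial_t\int\psi\,dM_u=\int A\mathsf v\cdot\nabla\psi\,dM_u,\qquad m^2j=\int\sigma\times\mathsf v\,dM_u$$
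for all smooth $\zeta(\sigma)$ and $\psi(\sigma)$.

By the first identity and the Hodge decomposition on $S^2$, $\mathsf v$ is a gradient in $\sigma$. The second identity, with linear $\psi$, shows that $\partial_tu\in L^2_{t,x}$. By the chain rule, it then becomes (3) with $n=u$ and $p=\partial_tu$. Thus $\mathsf v=\nabla\Psi_{u,\partial_tu}$.

The third identity and (5) now give $m^2j=u\times\Gamma_u\partial_tu$. By (4), $j\in L^2_{t,x}$ and $\partial_tu=-a_*u\times j-b_*j$.

**Step 5: the initial value.** Passing to the limit in (26) gives
$$\mathbf E\Big|\frac1t\int_0^t\int\psi\cdot(u_s-u_0)\,dx\,ds\Big|\le C_\psi\sqrt t.$$
Since $u$ is weakly continuous in time, $u(0)=u_0$ almost surely. ∎

Weak solutions of (1) need not be unique [1], so Theorem 3 asserts only subsequential convergence. The use of the current $u\times\nabla u$ to pass to weak limits is classical for sphere-valued maps (see [16]). Lemma 4 makes it available for configurations of unbounded energy.
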